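\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{app}{Application}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\GGG}{\mathcal G}
\newcommand{\DDD}{\mathcal D}
\newcommand{\AAA}{\mathcal A}
\newcommand{\BBB}{\mathcal B}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\ord}{ord}

\title[Isomorphisms of real-analytic diffeomorphism groups]
{Isomorphisms of Real-Analytic Diffeomorphism Groups of Euclidean Spaces and Cyclic Covers}
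\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a connected real-analytic manifold that is an infinite cyclic cover, and let $Y$ be any connected real-analytic manifold. We show that every abstract isomorphism between the groups of real-analytic diffeomorphisms of $X$ and of $Y$ is conjugation by a real-analytic diffeomorphism $X \to Y$. For these manifolds, this extends a theorem of \name{Filipkiewicz} to a category without compactly supported maps. In particular, the group of real-analytic diffeomorphisms of $\RR^n$ has only inner automorphisms, and it distinguishes $\RR^n$ from all other connected manifolds, exotic $\RR^4$'s included.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

All manifolds in this note are real-analytic, connected, second countable, of positive dimension and without boundary. For a manifold $X$ we write $\GGG(X)$ for the group of its real-analytic diffeomorphisms and $\DDD(X)$ for the group of its $C^\infty$ diffeomorphisms. The word \emph{analytic} always means real-analytic. After the work of \name{Whittaker} on homeomorphism groups \cite{Wh63}, \name{Filipkiewicz} obtained the following result \cite{Fi82}.

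\begin{thm}
\label{smooth.thm}
Every abstract isomorphism $\DDD(X) \to \DDD(Y)$ is conjugation by a $C^\infty$ diffeomorphism $X \to Y$.
\end{thm}

His proof also covers diffeomorphisms of class $C^r$, and the theorem has been extended to many other transformation groups by \name{Rubin}, \name{Banyaga} and \name{Rybicki} (see \cite{Ru89}, \cite{Ba97}, \cite{Ry95}). These proofs recover the manifold from elements with small support. In $\GGG(X)$ there are no such elements, since an analytic diffeomorphism that is the identity on a non-empty open set is the identity.

This leaves the problem of whether Theorem~\ref{smooth.thm} holds for $\GGG(X)$. Its most basic instance asks whether every automorphism of $\GGG(\RR^n)$ is inner. Some other groups without elements of small support have been treated. \name{D\'eserti} determined the automorphisms of the group of polynomial automorphisms of $\CC^2$ \cite{De06}. For $\CC^n$, \name{Kraft} and \name{Stampfli} determined their restrictions to the tame subgroup \cite{KS13}. \name{Cerveau} and \name{D\'eserti} treated germs of holomorphic diffeomorphisms in one variable \cite{CD22}. The infinitesimal version of our problem was solved by \name{Grabowski} \cite{Gb78}. For the groups $\GGG(X)$ themselves we know of no published result of this kind in dimension at least two.

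We solve the problem when one of the two manifolds has a symmetry of the following type.

\begin{defn}
A diffeomorphism $T \in \DDD(X)$ is a \emph{translation} if every compact set $K \subseteq X$ meets $T^m(K)$ for only finitely many $m \in \ZZ$. Thus $X$ has a translation if and only if it is an infinite cyclic cover of a smooth manifold.
\end{defn}

\begin{mthm}
Let $X$ be a manifold with a translation, let $Y$ be an arbitrary manifold, and let $\theta \colon \GGG(X) \to \GGG(Y)$ be an isomorphism of abstract groups. Then there is a unique analytic diffeomorphism $w \colon X \to Y$ such that
\[
\theta(f) = w \circ f \circ w^{-1} \quad \textrm{for all } f \in \GGG(X) \, .
\]
\end{mthm}

Nothing is assumed about the dimension or the topology of $Y$. The proof shows that $\theta$ is automatically measurable in the following sense.

\begin{defn}
The \emph{weak topology} on $\DDD(X)$ is the topology of locally uniform convergence of diffeomorphisms, of their inverses, and of all derivatives. It makes $\DDD(X)$ a Polish group. The subgroup $\GGG(X)$ is a Borel subset: a map is analytic if and only if, on each of countably many compact pieces of charts, its derivatives satisfy $|\partial^\nu f| \leq C^{|\nu|+1} \nu!$ for some $C \in \NN$. A map between such groups is \emph{Borel} if preimages of Borel sets are Borel.
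\end{defn}

\begin{thm}
\label{borel.thm}
Let $X$ and $Y$ be arbitrary manifolds. Every group isomorphism $\GGG(X) \to \GGG(Y)$ that is a Borel map is conjugation by a unique analytic diffeomorphism $X \to Y$.
\end{thm}

The strategy of proving measurability by means of algebraically defined sets is well known. \name{Kallman} applied it to groups of homeomorphisms and diffeomorphisms, using elements of small support \cite{Ka86}. We use conjugacy classes of translations instead. A small perturbation of a suitable analytic translation is analytically conjugate to it, whereas a diffeomorphism with a fixed point is not. Countably many such conjugacy conditions force a diffeomorphism to be close to the identity on a given compact set.

\begin{app}
Let $X$ be $\RR^n$ with $n \geq 1$, or a product $M \times \RR$, or the universal cover of a manifold whose fundamental group contains an element of infinite order. Then every automorphism of $\GGG(X)$ is inner, and $\GGG(Y)$ is isomorphic to $\GGG(X)$ if and only if $Y$ is diffeomorphic to $X$. In particular, if $Y$ is an exotic $\RR^4$, then $\GGG(Y)$ is not isomorphic to $\GGG(\RR^4)$.
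\end{app}

\begin{rem}
Compact manifolds have no translation, and neither do some open manifolds, such as the once punctured torus. When neither $X$ nor $Y$ has a translation, we prove only Theorem~\ref{borel.thm}.
\end{rem}

\section{Proof of the Main Theorem}
\label{main.sec}

Besides the weak topology we use the Whitney $C^1$ topology, which we call the \emph{strong topology}. It also makes $\DDD(X)$ a topological group. Among the smooth maps between two manifolds, the diffeomorphisms form a strongly open set, and sufficiently close maps are homotopic. By the theorems of \name{Whitney}, \name{Morrey} and \name{Grauert}, the analytic maps are strongly dense (see \cite{Gr58} and \cite[Chap.~2, Sections 1 and 5]{Hi76}). Hence $\GGG(X)$ is strongly dense in $\DDD(X)$.

A subset of a Polish space is a \emph{Souslin set} if it is a continuous image of a Borel subset of a Polish space. Souslin sets are stable under countable unions and intersections, finite products, and continuous images and preimages. A map between Borel subsets of Polish spaces is Borel if and only if its graph is a Souslin set. In particular, the inverse of a Borel bijection is Borel (see \cite[14.4 and 14.12]{Ke95}).

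In this section we abbreviate $\GGG = \GGG(X)$ and $\DDD = \DDD(X)$. To a complete smooth Riemannian metric $\rho$ on $X$ we attach two subsets of $\DDD$.
\begin{itemize}
\item $S_\rho$ consists of all $s \in \DDD$ for which there is a smooth function $\tau \colon X \to \RR$ with $|d\tau|_\rho \leq 1$ and $\tau \circ s > \tau + 2$ everywhere.
\item $U_\rho$ consists of the endpoints $u_1$ of all smooth isotopies $(u_r)_{r \in [0,1]}$ with $u_0 = \id$ and $|\partial_r u_r|_\rho \leq 1$ everywhere.
\end{itemize}
The set $S_\rho$ is strongly open, and its elements have no fixed points. The set $U_\rho$ is a strong neighbourhood of the identity. Indeed, if $u$ is strongly close to $\id$, we join each $x$ to $u(x)$ by a short geodesic. All the intermediate maps are then strongly close to $\id$, so they are diffeomorphisms.

The first lemma says that the elements of $S_\rho$ are stable, with one neighbourhood that works for all of them.

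\begin{lem}
\label{stable.lem}
If $s \in S_\rho \cap \GGG$ and $u \in U_\rho \cap \GGG$, then $us$ is conjugate to $s$ in $\GGG$.
\end{lem}

\begin{proof}
Choose $\tau$ and $(u_r)$ as above and put $s' = us$. We have
\begin{equation}
\label{increase.eq}
\tag{$\ast$}
\tau(u_r(s(x))) > \tau(x) + 1 \quad \textrm{for all } x \in X, \ r \in [0,1] \, .
\end{equation}
We first construct a smooth conjugacy by the classical method of fundamental domains. Let $\xi_r$ be the time-dependent vector field that generates $(u_r)$. Let $\chi \colon \RR \to [0,1]$ be smooth, equal to $0$ on $(-\infty, 1/3]$ and equal to $1$ on $[2/3, \infty)$. The field $(\chi \circ \tau)\, \xi_r$ is bounded and $\rho$ is complete, so this field generates an isotopy. Call its endpoint $k$. Then $k = \id$ on $\{\tau \leq 1/3\}$. If $\tau(x) \geq -1/3$, the path $r \mapsto u_r(s(x))$ stays in $\{ \tau > 2/3 \}$ by \eqref{increase.eq}, and therefore $k(s(x)) = s'(x)$.

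Put $A = \{ \tau \geq 0 \}$. Then $k(A) = A$ and $k(s(A)) = s'(A)$. Thus $k$ maps $F = A \setminus s(A)$ bijectively onto $F' = A \setminus s'(A)$. Along every orbit of $s$ or of $s'$, the function $\tau$ increases strictly from $-\infty$ to $+\infty$. Hence each $s$-orbit meets $F$ exactly once, and each $s'$-orbit meets $F'$ exactly once. So there is a unique bijection $h \colon X \to X$ with $h|_F = k|_F$ and $h s = s' h$.

If $-1/3 < \tau(x) < 0$, then $s(x) \in F$, and $h(x) = s'^{-1}(k(s(x))) = x = k(x)$. Therefore $h$ agrees with $k$ on the open neighbourhood $\{ \tau > -1/3 \} \setminus s(A)$ of $F$. By equivariance $h$ is everywhere a local diffeomorphism, so $h \in \DDD$.

By \eqref{increase.eq} the groups $\langle s \rangle$ and $\langle s' \rangle$ act freely and properly. Hence $X/\langle s \rangle$ and $X/\langle s' \rangle$ are analytic manifolds, and $h$ induces a smooth diffeomorphism $\bar h$ between them. By the approximation theorem, $\bar h$ is homotopic to an analytic diffeomorphism. Lift this homotopy to a homotopy $h_r \colon X \to X$ with $h_0 = h$. The homotopies $h_r s$ and $s' h_r$ lift the same homotopy and agree for $r = 0$, so they are equal. Thus $h_1$ is an equivariant lift of an analytic diffeomorphism. It follows that $h_1 \in \GGG$ and $h_1 s h_1^{-1} = s'$.
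\end{proof}

From now on we assume that $X$ has a translation $T$. We fix a complete Riemannian metric $\rho_0$ with distance function $d$.

\begin{lem}
\label{reach.lem}
Let $K \subseteq X$ be compact and let $0 < \varepsilon \leq 1$. There is a complete metric $\rho$ with the following property: for all $p \in K$ and $q \in X$ with $d(p,q) \geq \varepsilon$, some $s \in S_\rho$ satisfies $s(q) = p$.
\end{lem}

\begin{proof}
A partition of unity on $X/\langle T \rangle$ yields a smooth function $t \colon X \to \RR$ with $t \circ T = t + 3$. Let $N \neq \emptyset$ be a connected open set on which $t$ varies by less than $1$, and put $\Omega = T(N) \times N$. For $(p,q) \in \Omega$, choose $k \in \DDD$ with support in $N$ and $k(q) = T^{-1}(p)$. Then $s_0 = Tk$ satisfies $s_0(q) = p$ and $t \circ s_0 > t + 2$.

We construct a set $E \subseteq \DDD$ such that
\begin{enumerate}
\item[(i)] for all $p, q$ as in the statement, some $e \in E$ satisfies $(e(p), e(q)) \in \Omega$;
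\item[(ii)] the elements of $E$ have only finitely many different restrictions to any given compact set.
\end{enumerate}
This will prove the lemma. Indeed, by (ii) there is a smooth function $\lambda \geq 1$ with $|d(t \circ e)|_{\rho_0} \leq \lambda$ for all $e \in E$. The metric $\rho = \lambda^2 \rho_0$ is complete. Given $p$ and $q$, take $e$ as in (i) and take $s_0$ for the pair $(e(p), e(q))$. Then $s = e^{-1} s_0 e$ maps $q$ to $p$, and the function $\tau = t \circ e$ shows that $s \in S_\rho$.

Fix $o \in X$. Let $B_i$ be the closed ball of radius $i$ about $o$, and let $A_i$ be the compact shell $\{ i \leq d(o, \cdot) \leq i+1 \}$. Choose $m$ with $K \subseteq B_{m-1}$. The group $\DDD$ is transitive on ordered pairs of distinct points. Hence, by compactness, there is a finite set $E_m \subseteq \DDD$ such that each pair $(p,q) \in K \times B_{m+1}$ with $d(p,q) \geq \varepsilon$ is mapped into $\Omega$ by an element of $E_m$. These pairs include all of $K \times A_m$.

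Let $i > m$ and $q \in A_i$. A minimizing geodesic towards $o$ joins $q$, inside $X \setminus B_{i-1}$, to a point at distance $i - 1/2$ from $o$. So some diffeomorphism with support in $X \setminus B_{i-1}$ maps a neighbourhood of $q$ into $A_{i-1}$. By compactness there is a finite set $E_i$ of diffeomorphisms with support in $X \setminus B_{i-1}$ such that every point of $A_i$ is mapped into $A_{i-1}$ by one of them. Put
\[
E = \bigcup_{i \geq m} E_m E_{m+1} \cdots E_i \, .
\]
The elements of $E_i$ with $i > m$ fix $B_{i-1} \supseteq K$ pointwise. This gives both (i) and (ii).
\end{proof}

Now let $\theta \colon \GGG \to \GGG(Y)$ be an abstract isomorphism.

\begin{prop}
\label{sandwich.prop}
Let $K \subseteq X$ be compact and let $0 < \varepsilon \leq 1$. There are a set $Q \subseteq \GGG$ and a strong neighbourhood $U \subseteq \DDD$ of the identity such that
\begin{enumerate}
\item[(a)] $\theta(Q)$ is a Souslin subset of $\DDD(Y)$;
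\item[(b)] $U \cap \GGG \subseteq Q$;
\item[(c)] $d(u(p), p) < \varepsilon$ for all $u \in Q$ and $p \in K$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\rho$ from Lemma~\ref{reach.lem}, and let $s_1, s_2, \ldots$ be a weakly dense sequence in $S_\rho \cap \GGG$. We set $U = U_\rho$ and
\[
Q = \{ \, u \in \GGG \ | \ u s_j \textrm{ is conjugate to } s_j \textrm{ in } \GGG \textrm{ for every } j \, \} \, .
\]
Since $\theta$ is an isomorphism,
\[
\theta(Q) = \bigcap_j \, \{ \, h\, \theta(s_j)\, h^{-1}\, \theta(s_j)^{-1} \ | \ h \in \GGG(Y) \, \} \, .
\]
This proves (a), and (b) is Lemma~\ref{stable.lem}.

Suppose that (c) fails for $u \in Q$ and $p \in K$, and put $q = u(p)$. By Lemma~\ref{reach.lem} there is $s \in S_\rho$ such that $us$ fixes $q$. Let $\tau$ be a function as in the definition of $S_\rho$. Choose an open coordinate ball $N$ about $q$ so small that $\inf_N \tau \circ s > \sup_N \tau + 2$, and let $B \subseteq N$ be a smaller closed ball about $q$. If $k \in \DDD$ has support in $N$, then $sk \in S_\rho$. If moreover $k$ maps $B$ into a sufficiently small neighbourhood of $q$, then $usk$ maps $B$ into its interior $B^\circ$.

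So the set $\{ \, \tilde s \in S_\rho \ | \ u \tilde s(B) \subseteq B^\circ \, \}$ is not empty. It is strongly open, and hence it meets $\GGG$. It is also weakly open in $S_\rho$, and hence it contains some $s_j$. By Brouwer's theorem $u s_j$ has a fixed point. But $u s_j$ is conjugate to $s_j$, which has none. This contradiction proves (c).
\end{proof}

Countably many translates of $U$ need not cover $\DDD$, but they do cover the conjugacy class of a compactly supported diffeomorphism. We therefore locate an element of $\GGG$ by the way it conjugates such diffeomorphisms.

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{borel.thm}, which is proved in Section~\ref{borel.sec}, it suffices to show that the graph of $\theta$ is a Souslin subset of $\DDD \times \DDD(Y)$.

For $k \geq 1$ we apply Proposition~\ref{sandwich.prop} to the closed ball $B_k$ of radius $k$ about a fixed point, with $\varepsilon = 1/k$. We obtain sets $Q_k$ and $U_k$. After shrinking $U_k$, we may assume that it is strongly open and that its elements move every point by less than $1/k$. The homeomorphisms of $X$ form a topological group for the compact-open topology. Therefore
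\begin{equation}
\label{null.eq}
\tag{$\ast\ast$}
v_k \in Q_k U_k^{-1} \textrm{ for all } k \quad \Longrightarrow \quad v_k \to \id \textrm{ in the compact-open topology.}
\end{equation}

Choose a countable set $\AAA \subseteq \DDD \setminus \{ \id \}$ of compactly supported diffeomorphisms such that every non-empty open set contains the support of one of them. A diffeomorphism that commutes with all elements of $\AAA$ preserves their supports, so it is the identity. For $k \geq 1$, $\alpha \in \AAA$ and $b \in \GGG$ put
\[
O(k, \alpha, b) = \{ \, f \in \DDD \ | \ f \alpha f^{-1} \in U_k b \, \} \, .
\]
This set is weakly open. Indeed, if $f_n \to f$ weakly, the diffeomorphisms $f_n \alpha f_n^{-1}$ are supported in a common compact set, so they converge strongly to $f \alpha f^{-1}$. As $\GGG$ is strongly dense, the sets $O(k, \alpha, b)$ with $b \in \GGG$ cover $\DDD$ for fixed $k$ and $\alpha$. The weak topology is second countable, so there is a countable set $\BBB \subseteq \GGG$ such that, for all $k$ and $\alpha$, the sets with $b \in \BBB$ already cover $\DDD$.

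For each $k$ and $\alpha$ choose $a_{k,\alpha} \in \GGG$ with $\alpha \in U_k a_{k,\alpha}$, and define
\[
R(k, \alpha, b) = \{ \, f \in \GGG \ | \ f u f^{-1} \in Q_k b \textrm{ for some } u \in Q_k a_{k,\alpha} \, \} \, .
\]
The set $\theta(R(k,\alpha,b))$ is the first projection of
\[
\{ \, (h,v) \in \GGG(Y) \times \theta(Q_k a_{k,\alpha}) \ | \ h v h^{-1} \in \theta(Q_k b) \, \} \, ,
\]
so it is a Souslin set by (a). Moreover, $O(k,\alpha,b) \cap \GGG \subseteq R(k,\alpha,b)$. To see this, let $f$ belong to the left-hand side. The set $U_k a_{k,\alpha} \cap f^{-1} U_k b f$ is strongly open and contains $\alpha$. Hence it contains an analytic diffeomorphism $u$, and (b) shows that $f \in R(k,\alpha,b)$.

Let $\Gamma$ be the set of pairs $(f,h) \in \GGG \times \GGG(Y)$ such that
\[
f \notin O(k,\alpha,b) \ \textrm{ or } \ h \in \theta(R(k,\alpha,b)) \qquad \textrm{for all } k \geq 1, \ \alpha \in \AAA, \ b \in \BBB \, .
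\]
By the above, $\Gamma$ is a Souslin set that contains the graph of $\theta$. Conversely, let $(f, \theta(g)) \in \Gamma$ and $\alpha \in \AAA$. For each $k$ pick $b_k \in \BBB$ with $f \in O(k,\alpha,b_k)$. Then $g \in R(k,\alpha,b_k)$, so there is $u_k$ with
\[
u_k \in Q_k a_{k,\alpha} \subseteq Q_k U_k^{-1} \alpha
\quad \textrm{and} \quad
g u_k g^{-1} \in Q_k b_k \subseteq Q_k U_k^{-1} f \alpha f^{-1} \, .
\]
By \eqref{null.eq} we have $u_k \to \alpha$ and $g u_k g^{-1} \to f \alpha f^{-1}$ in the compact-open topology. Hence $g \alpha g^{-1} = f \alpha f^{-1}$ for every $\alpha \in \AAA$, and so $g = f$. Thus $\Gamma$ is the graph of $\theta$.
\end{proof}

\section{Proof of Theorem~\ref{borel.thm}}
\label{borel.sec}

In this section $X$ and $Y$ are arbitrary manifolds, and $\theta \colon \GGG(X) \to \GGG(Y)$ is a group isomorphism that is a Borel map. The usual automatic continuity theorem for Borel homomorphisms does not apply, because $\GGG(X)$ is not Polish in the weak topology. We prove a sequential substitute.

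We say that a sequence $f_n \in \GGG(X)$ \emph{tends analytically to the identity} if, in an analytic chart centred at any given point, there is a complex polydisc about the origin to which $f_n$ extends holomorphically for all large $n$, and on which $f_n \to \id$ uniformly. This notion does not depend on the charts, and it is preserved under conjugation by a fixed element of $\GGG(X)$. By Cauchy's estimates and the inverse function theorem, it implies weak convergence.

\begin{lem}
\label{sequence.lem}
If $f_n$ tends analytically to the identity, then $\theta(f_n) \to \id$ weakly.
\end{lem}

The proof uses the graph $G_0$ of \name{Kechris}, \name{Solecki} and \name{Todorcevic}, together with their Baire category argument \cite{KST99}.

\begin{proof}
Suppose not. After passing to a subsequence, there is a weakly open neighbourhood $W$ of the identity in $\DDD(Y)$ with $\theta(f_n) \notin W W^{-1}$ for all $n$. Choose words $\sigma_k \in \{0,1\}^k$, $k \geq 0$, such that every finite word is an initial segment of some $\sigma_k$. We define $g_0, g_1, \ldots \in \GGG(X)$ inductively by
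\[
g_k = \pi(\sigma_k)^{-1} f_{n_k}\, \pi(\sigma_k) \, , \quad \textrm{where} \quad
\pi(\sigma) = g_0^{\sigma(0)} \cdots g_{k-1}^{\sigma(k-1)} \ \textrm{ for } \sigma \in \{0,1\}^k \, .
\]
We claim that for a suitable choice of the indices $n_k$, the limit $\pi(x) = \lim_k \pi(x|k)$ exists for each $x \in \{0,1\}^\NN$, depends continuously on $x$, and is analytic. Here $x|k$ denotes the initial segment of length $k$.

Let $\delta$ be a complete metric for the weak topology on $\DDD(X)$. At step $k$ we take $n_k$ so large that $\delta(\pi(\sigma) g_k, \pi(\sigma)) < 2^{-k}$ for all $\sigma \in \{0,1\}^k$. This yields a continuous map $\pi \colon \{0,1\}^\NN \to \DDD(X)$.

To obtain analyticity we impose further conditions. Call $(\pi(\sigma)^{-1} f_n\, \pi(\sigma))_n$, for $\sigma \in \{0,1\}^k$, the \emph{sequences of level $k$}. There are finitely many of them, they are known before $n_k$ is chosen, and they tend analytically to the identity. Let $K_0 \subseteq K_1 \subseteq \ldots$ be compact sets that exhaust $X$. At the beginning of step $k$ we select finitely many charts, each with a polydisc $\Delta(3r)$ of radius $3r$ whose real points lie in the chart. We do this so that the sequences of level $k$ converge uniformly on each $\Delta(3r)$, and so that the real points of the smaller polydiscs $\Delta(r)$ cover $K_k$. For each of these charts we fix radii $3r = r_k > r_{k+1} > \ldots > 2r$. We require for all $l \geq k$:
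\begin{enumerate}
\item[(i)] the sequences of level $l$ converge uniformly to the identity on $\Delta(r_l)$;
\item[(ii)] $g_l$ is holomorphic on $\Delta(2r)$ and satisfies $|g_l - \id| < 2^{-l-1} r$ there.
\end{enumerate}
Condition (i) holds for $l = k$. Suppose that it holds for $l$. Since $g_l$ is a term of a sequence of level $l$, it is as close as we like to the identity on $\Delta(r_l)$ when $n_l$ is large. Then (ii) holds. Moreover, $g_l$ and $g_l^{-1}$ are then holomorphic and close to the identity on $\Delta((r_l + r_{l+1})/2)$. Every sequence of level $l+1$ is either a sequence of level $l$ or the conjugate of one by $g_l$. Hence (i) holds for $l+1$. Only finitely many charts have been selected by step $l$, so a single choice of $n_l$ meets all requirements.

By (ii), the products $g_k^{x(k)} \cdots g_l^{x(l)}$ are holomorphic on $\Delta(r)$ with values in $\Delta(2r)$. On the real points they converge to $\pi(x|k)^{-1} \pi(x)$ as $l \to \infty$, and this limit is analytic there by Montel's theorem. Thus $\pi(x)$ is analytic near every $K_k$, which proves the claim.

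The map $\theta \circ \pi \colon \{0,1\}^\NN \to \DDD(Y)$ is Borel, and countably many translates $Wh$ cover $\DDD(Y)$. So for some $h$ the Borel set $P = (\theta \circ \pi)^{-1}(Wh)$ is not meagre. It is then comeagre in the set of all extensions of some finite word, and we may take this word to be one of the $\sigma_k$. Hence there is $y \in \{0,1\}^\NN$ such that both concatenations $\sigma_k 0 y$ and $\sigma_k 1 y$ lie in $P$. By the definition of $g_k$ we have $\pi(\sigma_k 1 y) = f_{n_k} \pi(\sigma_k 0 y)$. It follows that $\theta(f_{n_k}) \in W W^{-1}$, a contradiction.
\end{proof}

Let $\Vect(X)$ be the Lie algebra of analytic vector fields on $X$. For a complete field $V$ we denote its flow by $\exp(rV)$.

\begin{lem}
\label{complete.lem}
Every $V \in \Vect(X)$ is a sum of two complete analytic vector fields.
\end{lem}

\begin{proof}
Let $\lambda \colon X \to [0, \infty)$ be smooth and proper. Choose a smooth function $\chi_0$ that equals $0$ on the shells $\lambda^{-1}[4i, 4i+1]$ and $1$ on the shells $\lambda^{-1}[4i+2, 4i+3]$, $i \in \NN$. By the approximation theorem there is an analytic function $\chi$ with $|\chi - \chi_0| \cdot |V\lambda| < 1$ everywhere. A trajectory of $\chi V$ needs time at least $1$ to cross a shell of the first kind, in either direction. So it stays in a compact set during any bounded time interval, and $\chi V$ is complete. The shells of the second kind show that $(1 - \chi) V$ is complete.
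\end{proof}

Let $V \in \Vect(X)$ be complete. By Lemma~\ref{sequence.lem}, $r \mapsto \theta(\exp(rV))$ is a continuous action of $\RR$ on $Y$ by analytic diffeomorphisms. By a theorem of \name{Bochner} and \name{Montgomery}, a continuous action of a Lie group by analytic diffeomorphisms is jointly analytic (see \cite{BM45} and \cite[Section~5.2]{MZ55}). Hence there is a unique complete field $\theta_* V \in \Vect(Y)$ with
\[
\theta(\exp(rV)) = \exp(r\, \theta_* V) \quad \textrm{for all } r \in \RR \, .
\]

\begin{prop}
\label{lie.prop}
The map $\theta_*$ extends to an isomorphism $\Vect(X) \to \Vect(Y)$ of real Lie algebras.
\end{prop}

\begin{proof}
Consider a path $c(r) = \exp(a_1(r) V_1) \cdots \exp(a_m(r) V_m)$, where the $V_i$ are complete analytic fields and the $a_i$ are polynomials that vanish at $0$. Then $\theta \circ c$ is the path of the same form with the fields $\theta_* V_i$. Let $\ord c \in \{1, 2, \ldots, \infty\}$ be the supremum of all $j$ such that $c(r) = \id + O(r^j)$ locally in every chart. We claim that
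\begin{equation}
\label{order.eq}
\tag{$\triangle$}
\ord (\theta \circ c) \geq \ord c \, .
\end{equation}
Suppose that $j = \ord(\theta \circ c) < \ord c$. In some chart of $Y$ we then have $\theta(c(r)) = \id + r^j Z + O(r^{j+1})$, where $Z$ is an analytic vector field that does not vanish at some point $y$. For $b > 0$ put
\[
f_n = c\big( (b/n)^{1/j} \big)^n \, .
\]
Near any point of $X$ and for small $r$, the map $c(r)$ is holomorphic on a fixed polydisc and equals $\id + O(r^{j+1})$ there. On a smaller polydisc we get $f_n = \id + O(n^{-1/j})$. So $f_n$ tends analytically to the identity, and $\theta(f_n)(y) \to y$ by Lemma~\ref{sequence.lem}. On the other hand, $\theta(f_n)$ is the $n$-th iterate of a map of the form $\id + (b/n) Z + o(1/n)$. For small $b$, the convergence of Euler's method shows that $\theta(f_n)(y)$ tends to the point reached from $y$ at time $b$ along $Z$. For small $b$ this point differs from $y$. This contradiction proves \eqref{order.eq}.

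Let $V_1, \ldots, V_m$ be complete with $\sum \mu_i V_i = 0$, where $\mu_i \in \RR$. The path $\prod \exp(r \mu_i V_i)$ has order at least $2$, so \eqref{order.eq} gives $\sum \mu_i\, \theta_* V_i = 0$. Together with Lemma~\ref{complete.lem}, this shows that $\theta_*$ extends uniquely to a linear map on $\Vect(X)$.

Let $V$ and $V'$ be complete. With a sign $\kappa$ that depends only on the convention for the bracket, we have
\[
\exp(rV) \exp(rV') \exp(-rV) \exp(-rV') = \id + \kappa\, r^2 [V, V'] + O(r^3) \, .
\]
Write $\kappa [V,V'] = V_1 + V_2$ with $V_1$ and $V_2$ complete. Multiplying the commutator by $\exp(-r^2 V_1) \exp(-r^2 V_2)$ gives a path of order at least $3$. By \eqref{order.eq},
\[
\kappa\, [\theta_* V, \theta_* V'] = \theta_* V_1 + \theta_* V_2 = \kappa\, \theta_* [V, V'] \, .
\]
As the complete fields span $\Vect(X)$, the map $\theta_*$ is a homomorphism of Lie algebras. The isomorphism $\theta^{-1}$ is Borel as well, and $(\theta^{-1})_*$ is inverse to $\theta_*$.
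\end{proof}

\begin{proof}[Proof of Theorem~\ref{borel.thm}]
\name{Grabowski}'s theorem states that every isomorphism between the Lie algebras of all analytic vector fields on two analytic manifolds is the push-forward by an analytic diffeomorphism \cite{Gb78}. By Proposition~\ref{lie.prop} we thus have $\theta_* = w_*$ for an analytic diffeomorphism $w \colon X \to Y$.

Let $f \in \GGG(X)$ and let $V$ be complete. Applying $\theta$ to the identity $f \exp(rV) f^{-1} = \exp(r f_* V)$ yields $\theta(f)_* w_* V = w_* f_* V$. So $g = w^{-1} \theta(f)^{-1} w f$ preserves all complete analytic vector fields. By Lemma~\ref{complete.lem} it preserves all of $\Vect(X)$. Comparing $V \neq 0$ with $\varphi V$, we see that $g$ preserves every analytic function $\varphi$. These functions separate points, so $g = \id$ and $\theta(f) = w f w^{-1}$.

If $w'$ also induces $\theta$, then $w^{-1} w'$ commutes with all analytic flows. It therefore preserves all complete analytic vector fields, and the same argument gives $w' = w$.
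\end{proof}

\section{Proof of the Application}

On $\RR^n$, adding a non-zero vector is a translation. On $M \times \RR$ we can take $(x,t) \mapsto (x, t+1)$. On a universal cover, every deck transformation of infinite order is a translation. So the Main Theorem applies to $X$ in each case. For $Y = X$ it says that every automorphism of $\GGG(X)$ is inner. For general $Y$ it says that an isomorphism between $\GGG(X)$ and $\GGG(Y)$ yields a diffeomorphism between $X$ and $Y$. Conversely, diffeomorphic manifolds are analytically diffeomorphic by the approximation theorem, so their groups are isomorphic. \qed

\end{document}
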